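# Convergence of an H(div)-conforming HDG scheme to weak solutions of the compressible Navier–Stokes equations for γ > 27/22

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unconditional convergence of a numerical method to weak solutions of the three-dimensional isentropic Navier–Stokes equations has been known only for adiabatic exponents γ > 3. We prove it for every γ > 27/22, for arbitrary finite-energy data and without artificial pressure. This covers monatomic gases (5/3), air (7/5) and polyatomic gases (4/3). The scheme extends the H(div)-conforming method of Lederer and Merdon for the steady compressible Stokes problem. The theorem also enlarges the known range of existence of weak solutions in bounded domains.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain and $Q=(0,T)\times\Omega$. We consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u, \tag{1}$$

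with $u|_{\partial\Omega}=0$, $p(\rho)=\rho^\gamma$, $\mu>0$ and $\mu+\lambda\ge0$. Put $P=p/(\gamma-1)$. The initial density and momentum satisfy $\rho_0\ge0$, $m_0=0$ on $\{\rho_0=0\}$, and
$$\mathcal E_0=\int_\Omega \frac{|m_0|^2}{2\rho_0}+P(\rho_0)<\infty .$$

A *weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1_0)$ with the following properties.

* The momentum equation holds, with its initial value, against $C_c^\infty([0,T)\times\Omega)$.
* For $b(\rho)=\rho$, and for all $b\in C^1[0,\infty)$ with $b'$ compactly supported, the equation
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0 \tag{2}$$
holds, with initial value $b(\rho_0)$, against $C_c^\infty([0,T)\times\overline\Omega)$.
* For a.e. $t$,
$$\int_\Omega\big(\tfrac12\rho|u|^2+P(\rho)\big)(t)+\int_0^t\!\!\int_\Omega\mu|\nabla u|^2+(\mu+\lambda)|\operatorname{div}u|^2\le\mathcal E_0 .$$

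### Previous results

*Numerical convergence.* Karper [K] proved convergence of a finite element scheme to a weak solution for $\gamma>3$; see also [FKM, FKP]. He noted that this range has no physical applications, and traced the restriction to the numerical diffusion in the continuity equation.

For physical exponents, the available results give measure-valued limits, and convergence to a strong solution when one exists [FL, FLMS]. The recent convergence theorem of [FLSY] for the Navier–Stokes–Fourier system assumes that the numerical solutions stay uniformly bounded. The stationary problem is treated for $\gamma>3/2$ in [PS]. To my knowledge, no unconditional convergence theorem to weak solutions of (1) is known for any $\gamma\le3$.

*Existence.* Weak solutions exist for $\gamma\ge9/5$ by Lions [L], and for $\gamma>3/2$ by Feireisl, Novotný and Petzeltová [FNP]. Two recent preprints go further. Hong, Peng and Zhu [HPZ] reach $\gamma>4/3$ on the torus and state an extension to smooth bounded domains. Liu and Zhang [LZ] reach $\gamma>9/8$ on $\mathbb R^3$. Both work with exact solutions of a system with artificial pressure.

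### What is new

Theorem 1 below lowers the threshold for numerical convergence from $3$ to $27/22\approx1.227$. It also gives weak solutions with no-slip conditions on bounded domains for $27/22<\gamma\le4/3$, a case not covered by the results above. It does not reach the whole-space existence threshold $9/8$.

The starting point is the idea of Lederer and Merdon [LM]: keep the velocity in $H(\operatorname{div})$, so that it interacts with gradients exactly as in the continuum. Their convergence proof also lifts the upwind mass flux to $H(\operatorname{div})$. We put this lifted flux into the momentum equation. The discrete continuity equation then holds pointwise, and the pressure term has no consistency error, even for Lipschitz test fields. This allows two further steps.

1. We test the scheme with an optimal transport field. The use of barycentric transport for pressure estimates is due to [HPZ], building on [S, ABC]. We replace their prescribed target by a local upper bound on the target density, as in Wasserstein projections [DMSV]. The field is then supported in a small subset of $\Omega$, and the estimate can be iterated.
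2. Numerical diffusion leaves a defect in (2) that is only bounded in $L^1$. We remove it from the effective viscous flux argument by a space–time Helmholtz projection.

## 2. The scheme and the theorem

Fix $\sigma\in(0,1]$, and put $\nu=h^\sigma$ and $\kappa=\nu/h\ge1$. The time step satisfies $T/\tau\in\mathbb N$ and $\tau\asymp h$. Implicit constants never depend on $h$, which is always small.

### Meshes

We use face-to-face, shape-regular, quasi-uniform tetrahedral meshes of sets $\Omega_h\subset\Omega$. Every compact subset of $\Omega$ lies in $\Omega_h$ for small $h$. Cells are denoted by $E$, and interior faces by $F=E|E'$. Discrete functions are extended by zero. Let $X_h$ be the piecewise constants and $\Pi_0$ the $L^2$ projection onto $X_h$. We require

$$\|g\|_6^2\lesssim\sum_Fh\,|g_E-g_{E'}|^2+\nu^{-1}\|g\|_2^2\qquad(g\in X_h). \tag{3}$$

If $\Omega_h=\Omega$ is a polyhedron, this follows from the usual discrete Sobolev inequality. For general $\Omega$, take a union of grid cubes of side $\asymp\sqrt\nu$, each subdivided into cells. Then (3) follows by applying that inequality on each cube and summing.

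### The viscous term

As in [LM], a discrete velocity $u\in V_h$ has two components. The first is a piecewise affine field in $H_0(\operatorname{div},\Omega_h)$, also written $u$. The second is an affine tangential field $u^f$ on each face, zero on boundary faces. On $\partial E$ put $\delta u=u^f-u_{\rm tan}$. Define

$$|u|_J^2=\sum_Eh^{-1}\|\delta u\|_{L^2(\partial E)}^2,\qquad \|u\|_{1,h}^2=\|\nabla_hu\|_2^2+|u|_J^2,$$

$$A_h^0(u,v)=\sum_E(\nabla u,\nabla v)_E+(\nabla u\,n,\delta v)_{\partial E}+(\nabla v\,n,\delta u)_{\partial E}+\frac\alpha h(\delta u,\delta v)_{\partial E},$$

and $A_h(u,v)=\mu A_h^0(u,v)+(\mu+\lambda)(\operatorname{div}u,\operatorname{div}v)$. The penalty $\alpha$ is fixed and sufficiently large.

### The fluxes

Let $u_{EF}$ be the mean of $u\cdot n_E$ over $F$, and let $x_\pm=\max(\pm x,0)$. For $g\in X_h$, let $q[g]\in H_0(\operatorname{div},\Omega_h)$ be the lowest-order Raviart–Thomas field with

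$$q[g]\cdot n_E=g_Eu_{EF}+c_{EF}(g_E-g_{E'}),\qquad c_{EF}=\kappa+(u_{EF})_- . \tag{4}$$

This is the upwind flux plus a penalty on density jumps. Such penalties also appear in [K, FLMS].

Set $\rho^0=\Pi_0\rho_0+h$ and $u^0=\Pi_0m_0/\rho^0$ on $\Omega_h$. For $n\ge1$, find $(\rho^n,u^n)\in X_h\times V_h$ such that, with $q^n=q[\rho^n]$ formed from $u^n$,

$$\frac{\rho^n-\rho^{n-1}}\tau+\operatorname{div}q^n=0, \tag{5}$$

$$M^n(v)+A_h(u^n,v)-(p(\rho^n),\operatorname{div}v)=0\qquad(v\in V_h). \tag{6}$$

Here

$$M^n(v)=\int\frac{\rho^nu^n-\rho^{n-1}u^{n-1}}\tau\cdot v+\sum_E\Big(-\int_Eu^n\cdot(q^n\cdot\nabla)v+\int_{\partial E}(q^n\cdot n_E)\,u^{n,\rm up}\cdot v\Big),$$

and $u^{n,\rm up}$ is the trace of $u^n$ from the upwind side with respect to $q^n$. Let $\rho_h,u_h,q_h$ equal $\rho^n,u^n,q^n$ on $((n-1)\tau,n\tau]$.

**Theorem 1.** *Let $\gamma>27/22$, and let $\sigma\in(0,1]$ satisfy*

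$$\sigma\gamma(3-2\gamma)<(\gamma-1)(2\gamma-1). \tag{7}$$

*The scheme has solutions with $\rho^n>0$. Every sequence of solutions with $h\to0$ has a subsequence converging to a weak solution $(\rho,u)$ of (1), in the following sense:*

* *$u_h\rightharpoonup u$ in $L^2(0,T;L^6)$;*
* *$\rho_h\to\rho$ in $L^r(Q)$ for $1\le r<\gamma$, and $\rho_hu_h\to\rho u$ in $L^1(Q)$;*
* *$p(\rho_h)\to p(\rho)$ and $\rho_hu_h\otimes u_h\to\rho u\otimes u$ in $L^1((0,T)\times O)$ for every $O\Subset\Omega$.*

Any $\sigma\le40/81$ satisfies (7) for all $\gamma>27/22$. The choice $\sigma=1$ adds diffusion of the same order as upwinding. It is allowed for $\gamma>(3+\sqrt5)/4\approx1.309$, and so for $\gamma=4/3$, $7/5$ and $5/3$.

### Standard finite element facts

We use inverse and trace inequalities freely. From [DE, Ch. 5] we take

$$\|u\|_6\lesssim\|u\|_{1,h},\qquad \|u(\cdot+y)-u\|_{L^1(\mathbb R^3)}\lesssim|y|\,\|u\|_{1,h}. \tag{8}$$

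These follow from BV estimates on $\mathbb R^3$, so the constants are uniform in $\Omega_h$.

Define $G_hu|_E=\nabla u+|E|^{-1}\int_{\partial E}\delta u\otimes n$. Then $\|G_hu-\nabla_hu\|_2\lesssim|u|_J$, and

$$A_h^0(u,v)=(G_hu,G_hv)+O(|u|_J|v|_J).$$

For large $\alpha$ we have $A_h^0(u,u)\ge\|G_hu\|_2^2$ and $A_h^0(u,u)\gtrsim\|u\|_{1,h}^2$. For a matrix field $\Psi\in H^1(\mathbb R^3)$, cellwise integration by parts gives

$$|(G_hu,\Psi)+(u,\operatorname{div}\Psi)|=\Big|\sum_E(\delta u,(\Psi-\Pi_0\Psi)n)_{\partial E}\Big|\lesssim h|u|_J\|\nabla\Psi\|_2. \tag{9}$$

Let $v$ be Lipschitz with compact support in $\Omega_h$. Let $I_hv\in V_h$ consist of its Brezzi–Douglas–Marini interpolant and the facewise $L^2$ projection of $v_{\rm tan}$. Then

$$\operatorname{div}I_hv=\Pi_0\operatorname{div}v,\qquad G_hI_hv=\Pi_0\nabla v,$$
$$\|I_hv-v\|_\infty\lesssim h\|\nabla v\|_\infty,\qquad\|I_hv\|_{1,h}\lesssim\|\nabla v\|_2 .$$

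If also $v\in H^2$, then $|I_hv|_J\lesssim h\|\nabla^2v\|_2$. With (9) this yields

$$A_h(u,I_hv)=-\mu(u,\Delta v)+(\mu+\lambda)(\operatorname{div}u,\operatorname{div}v)+O(h\|u\|_{1,h}\|\nabla^2v\|_2). \tag{10}$$

## 3. Stability

Within one time step we drop the index $n$ and write $\rho^\circ,u^\circ$ for the previous values.

For given $u$, equation (5) is linear in $\rho$. After multiplication by the cell volumes, its matrix has nonpositive off-diagonal entries and positive column sums. So it has a unique solution, which is positive and depends continuously on $u$. Mass is conserved.

Put $d_b(x,y)=b(x)-b(y)-b'(y)(x-y)$. Multiplying (5) by $b'(\rho)$ and using (4) gives

$$\frac{b(\rho)-b(\rho^\circ)}\tau+\operatorname{div}q[b(\rho)]+(\rho b'(\rho)-b(\rho))\operatorname{div}u=-R_b, \tag{11}$$

$$R_b|_E=\frac{d_b(\rho_E^\circ,\rho_E)}\tau+\sum_{F=E|E'}\frac{|F|}{|E|}c_{EF}\,d_b(\rho_{E'},\rho_E).$$

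Since (5) holds pointwise, integration by parts gives, for every piecewise Lipschitz $v$,

$$M(v)=\int\rho^\circ\frac{u-u^\circ}\tau\cdot v+\sum_E\Big(\int_E(q\cdot\nabla)u\cdot v+\int_{\partial E}(q\cdot n)_-(u-u^{\rm ext})\cdot v\Big), \tag{12}$$

where $u^{\rm ext}$ is the trace from the neighbouring cell. Taking $v=u$ and using (5) again,

$$M(u)=\frac1{2\tau}\int\big(\rho|u|^2-\rho^\circ|u^\circ|^2+\rho^\circ|u-u^\circ|^2\big)+\frac12\sum_F\int_F|q\cdot n|\,|u-u^{\rm ext}|^2 .$$

Let $\mathcal E^n=\int\frac12\rho^n|u^n|^2+P(\rho^n)$. By (11) with $b=P$, the left side of (6) at $v=u$ is at least

$$\frac{\mathcal E^n-\mathcal E^{n-1}}\tau+A_h(u,u)+\int R_P+\frac1{2\tau}\int\rho^\circ|u-u^\circ|^2. \tag{13}$$

This is positive for large $\|u\|_{1,h}$, so Brouwer's theorem gives a solution of (5)–(6). For any solution, (13) is nonpositive. Jensen's inequality gives $\limsup_{h\to0}\mathcal E^0\le\mathcal E_0$.

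Let $T_k(x)=\min(x,k)$. Put $L_k(x)=x\log x$ for $x\le k$, and $L_k(x)=x\log k+x-k$ for $x\ge k$. Then $L_k$ is convex and $xL_k'-L_k=T_k$. Summing (11) with $b=L_1$ shows that $R_{L_1}\ge0$ is bounded in $L^1(Q)$. Set $H=P+L_1$ and

$$D(t)=1+\|u\|_{1,h}^2+\int R_H+\frac1\tau\int\rho^\circ|u-u^\circ|^2 .$$

We have proved

$$\sup_n\mathcal E^n+\int_0^TD\,dt\lesssim1,\qquad \int d_H(\rho^\circ,\rho)+\kappa\sum_Fh^3d_H(\rho_{E'},\rho_E)\lesssim hD. \tag{14}$$

Put $\omega(x,y)=|x-y|^2/\max(x,y)$. We have $H''(x)\gtrsim x^{-1}+x^{\gamma-2}$, and by homogeneity $d_P(x,y)\asymp\max(x,y)^{\gamma-2}|x-y|^2$. Therefore

$$\omega(x,y)+\omega(x,y)^\gamma+|x^{\gamma/2}-y^{\gamma/2}|^2\lesssim d_H(x,y). \tag{15}$$

Define
$$\gamma_1=\min(\gamma,3/2),\qquad a=\min(\sigma/2,\;1-1/\gamma_1).$$
Apply (3) to $\rho^{\gamma/2}$, and use inverse inequalities and $\nu\ge h$. This gives

$$\|\rho\|_\infty\lesssim h^{-3/\gamma},\qquad\|\rho\|_{3\gamma}^\gamma\lesssim D/\nu,\qquad h^2\|\rho\|_\infty\lesssim h^2\Big(\frac D{h\nu}\Big)^{1/\gamma}\lesssim h^{2a}D. \tag{16}$$

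## 4. Consistency for Lipschitz test fields

Write $m_h=\rho_hu_h$, $\Theta_h=\rho_hu_h\otimes u_h$ and $p_h=p(\rho_h)$. A hat denotes the continuous, piecewise affine interpolant in time of the nodal values. Let $\rho^*|_E$ be the sum of $\rho_E^\circ$, $\rho_E$ and the values $\rho_{E'}$ on the neighbours of $E$. Let $\mathcal B$ be the set of $b\in C^2[0,\infty)$ with $b(0)=0$ and $b'$ compactly supported.

**Lemma 2.** *The following hold for a.e. $t$.*

(a) *There is $Z(t)\ge0$, constant on each time step, such that*
$$Z+Z^2\lesssim h^aD,\qquad\int_{\Omega_h}\frac{|q_h-m_h|^2+|\hat m-m_h|^2}{\rho^*}\lesssim Z^2 .$$

(b) *The $L^1(\Omega)$ norms of $\hat\rho-\rho_h$, $\hat m-m_h$, $q_h-m_h$ and $\hat\Theta-\Theta_h$ are $O(h^aD)$.*

(c) *For Lipschitz $v$ with compact support in $\Omega_h$,*
$$\Big|\int\big(\partial_t\hat m\cdot v-\Theta_h:\nabla v-p_h\operatorname{div}v\big)+A_h(u_h,I_hv)\Big|\lesssim h^aD\,\|\nabla v\|_\infty. \tag{17}$$

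(d) *For $b\in\mathcal B$, the $L^1(\Omega)$ norms of $\widehat{b(\rho)}-b(\rho_h)$ and $q[b(\rho_h)]-b(\rho_h)u_h$ are $O(h^aD)$. Moreover $|R_b|\lesssim R_H$, and the total variation of $b(\rho_h)$ in $(0,T)\times\Omega_h$ is $O(h^{-1/2})$.*

**Proof.** By (4), on each cell

$$|q[g]-gu|\lesssim|g|\,h|\nabla u|+\sum_{F=E|E'}(\kappa+|u_{EF}|)\,|g_E-g_{E'}|. \tag{18}$$

Put $j_F=(\kappa+|u_{EF}|)|\rho_E-\rho_{E'}|$ and $\rho_F=\max(\rho_E,\rho_{E'})$. Since $u\cdot n$ is continuous, $u_{EF}$ can be estimated from the denser side of $F$. Hence

$$\sum_Fh^3\rho_F|u_{EF}|^2\lesssim\int\rho|u|^2\lesssim1. \tag{19}$$

(a) Define $Z^2=Z_1^2+\nu D$, where

$$Z_1^2=\int\big(\rho h^2|\nabla_hu|^2+\rho^\circ|u-u^\circ|^2+\omega(\rho^\circ,\rho)|u|^2\big)+\sum_Fh^3\omega(\rho_E,\rho_{E'})|u_{EF}|^2 .$$

By (14) and (15), $\sum_Fh^3j_F^2/\rho_F\lesssim Z^2$. The integral bound in (a) now follows from (18) and
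$$|\hat m-m_h|\le\rho^\circ|u-u^\circ|+|\rho-\rho^\circ||u|.$$

The energy bound, (19), and $\int\rho^\circ|u-u^\circ|^2\le\tau D\lesssim1$ give $Z_1\lesssim1$.

We also have $Z_1^2\lesssim h^{2a}D^2$. For the first two terms this follows from (16) and $\tau\asymp h$. For the other two, use $\omega^{\gamma_1}\lesssim d_H$, Hölder's inequality, an inverse inequality and (8). They are bounded by a multiple of

$$(hD)^{1/\gamma_1}\|u\|_{2\gamma_1/(\gamma_1-1)}^2\lesssim(hD)^{1/\gamma_1}h^{2-3/\gamma_1}D\le h^{2a}D^2 .$$

Thus $Z_1+Z_1^2\lesssim h^aD$. Since $\nu\le h^{2a}$, (a) follows.

(b) Use (a), (14), the Cauchy–Schwarz inequality, and $\|\sqrt\rho\,u-\sqrt{\rho^\circ}u^\circ\|_2\lesssim Z$.

(c) Since $\gamma>6/5$, the first bound in (16) gives $H''\gtrsim h^2$ on $(0,\|\rho\|_\infty]$. By (14),
$$h^2\kappa^2\sum_Fh^3|\rho_E-\rho_{E'}|^2\lesssim\nu D .$$
Together with (16), (18) and (19), this gives

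$$h^2\sum_Fh^3j_F^2+h^2\|q\|_2^2\lesssim\nu D+h^2\|\rho\|_\infty\lesssim h^{2a}D. \tag{20}$$

Test (6) with $I_hv$. The pressure term equals $(p_h,\operatorname{div}v)$ exactly. By (12) and (20),

$$|M(I_hv-v)|\lesssim\big(Z+h\|q\|_2\|u\|_{1,h}\big)\|\nabla v\|_\infty\lesssim h^aD\|\nabla v\|_\infty .$$

Since $v$ is continuous, $M(v)=\int\partial_t\hat m\cdot v-(u\otimes q):\nabla v$. It remains to bound $\int|u||q-\rho u|$.

In the face terms of (18), bound $|u|$ on $E\cup E'$ by its maximum on the denser cell plus its oscillation on $E\cup E'$. These oscillations satisfy $\sum_Fh^3\operatorname{osc}^2\lesssim h^2\|u\|_{1,h}^2$. Hence

$$\int|u||q-\rho u|\lesssim Z+h\|u\|_{1,h}\Big(\sum_Fh^3j_F^2\Big)^{1/2}\lesssim h^aD .$$

(d) We have $|b''|\lesssim H''$, which gives $|R_b|\lesssim R_H$. Also $|b(x)-b(y)|^2\lesssim\omega(x,y)$, so by (14)

$$\|b(\rho)-b(\rho^\circ)\|_2^2+\kappa\sum_Fh^3|b(\rho_E)-b(\rho_{E'})|^2\lesssim hD .$$

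The remaining claims follow from (18) and the Cauchy–Schwarz inequality. ∎

## 5. A transport field with small support

Fix an open ball $B\Supset\Omega$, an open set $O\Subset\Omega$, and numbers $K,\Lambda>1$. Parts (a), (c) and (d) below adapt the construction of [HPZ]. Part (b) is the gain from the density constraint.

**Lemma 3.** *To each positive $f\in C(\overline B)$ one can assign a $\Lambda$-Lipschitz map $Y_f=\mathrm{id}+v_f:B\to\mathbb R^3$ with the following properties. Put $\ell=(K^{-1}\int_Bf)^{1/3}$.*

(a) *Almost everywhere, $|\nabla Y_f\,\xi|^2\le\Lambda\,\xi\cdot\nabla Y_f\,\xi$ for all $\xi\in\mathbb R^3$.*

(b) *$v_f$ is supported in $\overline O$, $|v_f|\le\ell$, and*
$$\|\nabla v_f\|_2^2\le\frac{12\Lambda}K\int_O(f-K/2)_+ .$$

(c) *$\operatorname{div}Y_f\ge\Lambda$ a.e. on $\{x\in O:\operatorname{dist}(x,\partial O)>\ell,\ f(x)\ge K\Lambda^3\}$.*

(d) *If $\Phi:B\to B$ pushes $f\,dx$ forward to $f'\,dx$, then*
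$$\int_B|Y_{f'}\circ\Phi-Y_f|^2f\le\Lambda\int_B(Y_{f'}\circ\Phi-Y_f)\cdot(\Phi-\mathrm{id})\,f .$$

**Proof.** Call a measure $\pi=f(x)\,dx\,\pi_x(dy)$ on $\overline B\times\mathbb R^3$, with $\pi_x$ probability measures, *admissible* if its second marginal $\pi^2$ satisfies $\pi^2\le K\,dy$ on $O$. There is no constraint outside $O$. Put $\varepsilon=1/(\Lambda-1)$ and minimise

$$\int|y-x|^2d\pi+\varepsilon\int|v_\pi|^2f\,dx,\qquad v_\pi(x)=\int(y-x)\,\pi_x(dy).$$

The admissible set is convex, nonempty and weakly closed. A minimising sequence has bounded second moments, so a subsequence converges weakly, with $v_\pi$ converging weakly in $L^2$. Hence a minimiser $\pi$ exists. By strict convexity, $v=v_\pi$ does not depend on the minimiser. Put

$$Y=x+v,\qquad z=x-\varepsilon v=\varepsilon(\Lambda x-Y).$$

The first-order optimality condition says:

$$\pi\text{ minimises }\int|y-z(x)|^2d\pi\text{ among admissible plans, with }z\text{ held fixed.} \tag{21}$$

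(a) By (21), the image of $\pi$ under $(x,y)\mapsto(z(x),y)$ is optimal between its marginals for the quadratic cost. Its support $\Gamma$ is therefore monotone [V, Ch. 2]. Averaging over $\pi_x$ and $\pi_{x'}$ gives $(Y(x)-Y(x'))\cdot(z(x)-z(x'))\ge0$ for $x,x'$ outside a null set. Equivalently,
$$|Y(x)-Y(x')|^2\le\Lambda(Y(x)-Y(x'))\cdot(x-x').$$
So $Y$ has a $\Lambda$-Lipschitz representative, and (a) holds.

(d) Given $x$, draw $y$ from $\pi_x$ and $y'$ from $\pi'_{\Phi(x)}$, where $\pi'$ is a minimiser for $f'$. The law of $(x,y')$ is admissible for $f$, and the law of $(\Phi(x),y)$ is admissible for $f'$. Add the two resulting inequalities (21) and average over $y,y'$. This gives
$$\int(Y_{f'}\circ\Phi-Y_f)\cdot(z'\circ\Phi-z)\,f\ge0,$$
which is (d).

(b) Let $U$ be the largest open subset of $O$ on which $\pi^2=K\,dy$. We claim that for $(z_0,y_0)\in\Gamma$, the open ball with centre $z_0$ and radius $|y_0-z_0|$ lies in $U$.

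Suppose it contains a point $y_1\notin U$. Then every neighbourhood of $y_1$ can receive additional mass without violating the constraint. Redirect to such a neighbourhood a small part of the mass with $(z(x),y)$ near $(z_0,y_0)$. This lowers the cost in (21), a contradiction. Since $K|U|\le\int f$, the claim also gives $|y_0-z_0|\le\ell$.

For a.e. $x$, let $r(x)\le\ell$ be the $\pi_x$-essential supremum of $|y-z(x)|$. Then
$$(1+\varepsilon)|v|=|Y-z|\le r,\qquad |x-z|=\varepsilon|v|.$$
If $r(x)>0$, then $|x-z|<r$, so $x\in U$. If $r(x)=0$, then $v(x)=0$ and $\pi_x=\delta_x$. Hence $|v|\le\ell$, and mass outside $U$ does not move.

It follows that $K|U|\le\int_Uf$, and so $|U|\le2K^{-1}\int_O(f-K/2)_+$. Also $\nabla v=0$ a.e. outside $U$, and $\int_U\operatorname{div}v=0$. By (a), $|\nabla Y|^2\le\Lambda\operatorname{div}Y$ in the Frobenius norm. Therefore
$$\|\nabla v\|_2^2\le\int_U(\Lambda\operatorname{div}Y+3)=3(\Lambda+1)|U|\le6\Lambda|U|.$$

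(c) Since $|\nabla Y|^2\le\Lambda\operatorname{div}Y$, it suffices to show $|\nabla Y|\ge\Lambda$. Where $\det\nabla z=0$, this holds because $\Lambda$ is an eigenvalue of $\nabla Y$.

A monotone set is at most single-valued over Lebesgue-a.e. point [AA]. By the area formula, the preimage under $z$ of a null set is null within $\{\det\nabla z\ne0\}$. So $\pi_x=\delta_{Y(x)}$ a.e. on $\{\det\nabla z\ne0\}$. For any compact subset $A$ of this set lying in $O$ at distance more than $\ell$ from $\partial O$, we have $Y(A)\subset O$ and

$$\int_Af\le\pi^2(Y(A))\le K|Y(A)|\le K\int_A|\det\nabla Y| .$$

Thus $|\det\nabla Y|\ge f/K$ a.e. there, which proves (c). ∎

## 6. Integrability of the density

For open $O\Subset\Omega$ put

$$N(k,O)=\int_0^T\!\!\int_O\rho_h^\gamma\,1_{\{\rho_h>k\}},\qquad\varepsilon_h=h^a|\log h| .$$

Let $s_*>\gamma$ solve $3s_*^2/(1+3s_*)=\gamma$. The left side is increasing and equals $27/22$ at $3/2$. So $s_*>3/2$.

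**Proposition 4.** *For $0\le\theta<s_*-\gamma$ and $O\Subset\Omega$,*
$$N(k,O)\le C_{\theta,O}\,(k^{-\theta}+\varepsilon_h)\qquad(k\ge1). \tag{22}$$

**Proof.** Fix $O'\Subset O\Subset O''\Subset\Omega$. Constants below do not depend on $K$ or $\Lambda$.

*Step 1: smoothing at the mesh scale.* Let $\eta(x)=c_hh^{-3}(e^{-|x|/h}-h^3)_+$, normalised to have integral one, so that $c_h\asymp1$. This kernel is even, Lipschitz and supported in $\{|x|\le3h|\log h|\}$. It satisfies $\eta\gtrsim h^{-3}$ on $\{|x|\le h\}$, and $\eta(x+y)\lesssim1+\eta(x)$ for $|y|\le2h$. Hence

$$g\lesssim\eta*g\quad(0\le g\in X_h),\qquad\eta*\rho^*\lesssim1+\eta*(\rho^\circ+\rho)\lesssim h^{-3}. \tag{23}$$

On $B$ define

$$f=1+\eta*\hat\rho,\qquad w=\frac{\eta*q_h}f,\qquad(\tilde m,\tilde\Theta,\tilde p)=\eta*(\hat m,\hat\Theta,p_h),\qquad e=\tilde m-fw .$$

Since $q_h\in H_0(\operatorname{div})$, equation (5) gives $\partial_tf+\operatorname{div}(fw)=0$ exactly. By the Cauchy–Schwarz inequality, $\tilde\Theta-\tilde m\otimes\tilde m/f$ is positive semidefinite. In particular $\int|\tilde m|^2/f\lesssim1$.

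At time $t=(n-1+\vartheta)\tau$ with $0<\vartheta<1$, (23) gives $f\gtrsim(\vartheta(1-\vartheta)+h^3)\,\eta*\rho^*$. Also
$$|e|^2\le(\eta*\rho^*)\;\eta*\big(|\hat m-q_h|^2/\rho^*\big).$$
Put $\tilde Z^2=\int|e|^2/f$. Lemma 2(a) gives $\tilde Z^2\lesssim Z^2/(\vartheta(1-\vartheta)+h^3)$. Integrating over each time step,

$$\int_0^T(\tilde Z+\tilde Z^2)\,dt\lesssim\varepsilon_h. \tag{24}$$

*Step 2: the inertial terms.* Let $Y(t)=Y_{f(t)}=\mathrm{id}+v(t)$. For fixed $h$, the field $w$ is bounded, Lipschitz in $x$ and compactly supported in $B$. Its flow $\Phi_t$ pushes $f(0)$ to $f(t)$, and $(t,x)\mapsto(t,\Phi_t(x))$ is bi-Lipschitz.

By Lemma 3(d), the curve $t\mapsto Y(t)\circ\Phi_t$ is Lipschitz in $L^2(B)$. Since $Y$ is also Lipschitz in $x$, it follows that $Y\in H^1((0,T)\times B)$. Put $\dot Y=\partial_tY+(w\cdot\nabla)Y$. Taking difference quotients in Lemma 3(d) gives, for a.e. $t$,

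$$\int f|\dot Y|^2\le\Lambda\int fw\cdot\dot Y. \tag{25}$$

We have the identity

$$\tilde m\cdot\partial_tY+\tilde\Theta:\nabla Y=(fw+e)\cdot\dot Y+\Big(\tilde\Theta-\frac{\tilde m\otimes\tilde m}f\Big):\nabla Y+\frac{\tilde m\otimes e}f:\nabla Y .$$

By (25) and Young's inequality, the first term on the right has integral at least $-\Lambda\tilde Z^2/4$. The second is nonnegative by Lemma 3(a). The third has integral $O(\Lambda\tilde Z)$. So (24) gives

$$\int_0^T\!\!\int_B\big(\tilde m\cdot\partial_tY+\tilde\Theta:\nabla Y\big)\ge-C\Lambda\varepsilon_h. \tag{26}$$

*Step 3: the pressure.* Use the test field $\eta*v(t)$ in (17), and replace $\Theta_h$ by $\hat\Theta$ using Lemma 2(b). Integrate over $(0,T)$, and integrate by parts in time. The endpoint terms are bounded because $|v|\lesssim1$. The integrals of $\tilde p$ and $\operatorname{tr}\tilde\Theta$ are bounded by the energy. With (26) we obtain

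$$\int_0^T\!\!\int_B\tilde p\,\operatorname{div}Y\lesssim1+\|\nabla v\|_{L^2((0,T)\times B)}+\Lambda\varepsilon_h\lesssim1+\|\nabla v\|_{L^2((0,T)\times B)}^2+\Lambda\varepsilon_h. \tag{27}$$

Take $K\ge K_0\ge4$, with $K_0$ so large that $\ell<\operatorname{dist}(O',\partial O)$. On the second half of each time step, (23) gives $f\gtrsim\rho_h$ and $\tilde p\gtrsim p_h$. Since $\operatorname{div}Y\ge0$, Lemma 3(c) bounds the left side of (27) below by $c\Lambda N(C_0K\Lambda^3,O')$.

By Jensen's inequality, $(f-K/2)_+\le\eta*(\hat\rho-K/4)_+$. Lemma 3(b) therefore gives
$$\|\nabla v\|_{L^2((0,T)\times B)}^2\lesssim\Lambda\big(K^{-\gamma}N(K/4,O'')+h\big),$$
where the term $h$ accounts for $\rho^0$. We conclude that

$$N(C_0K\Lambda^3,O')\lesssim\Lambda^{-1}+K^{-\gamma}N(K/4,O'')+\varepsilon_h. \tag{28}$$

*Step 4: iteration.* The energy bound gives (22) with $\theta=0$. Suppose (22) holds for some $\theta$ and all subdomains. Taking $\Lambda=K^{\gamma+\theta}$ in (28) gives it, for all subdomains, with

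$$\theta'=\frac{\gamma+\theta}{1+3(\gamma+\theta)} .$$

Bounded values of $k$ are covered by the energy. The iterates starting from $0$ increase to the fixed point $s_*-\gamma$. So finitely many steps exceed any smaller exponent. ∎

**Corollary 5.** *There is $\delta>0$ such that, for each $O\Subset\Omega$, the functions $p_h$ and $\Theta_h$ are bounded in $L^{1+\delta}((0,T)\times O)$, and $m_h$ is bounded in $L^{2+\delta}(0,T;L^{6/5+\delta}(O))$.*

**Proof.** Fix $\theta\in(0,s_*-\gamma)$ with $\gamma+\theta>3/2$. By (16) and (22), for small $\delta'>0$,

$$\int_0^T\!\!\int_O\rho_h^{\gamma+\delta'}\lesssim1+\int_1^{Ch^{-3/\gamma}}k^{\delta'-1}(k^{-\theta}+\varepsilon_h)\,dk\lesssim1 .$$

Next we show that $\rho_h$ is bounded in $L^\gamma(0,T;L^s(O))$ for some $s>3/2$. This is clear if $\gamma>3/2$, so let $\gamma\le3/2$. Split $\rho_h$ at the level $k_h=\varepsilon_h^{-1/\theta}$. By (22), the part $\rho_h1_{\{\rho_h\le k_h\}}$ is bounded in $L^s((0,T)\times O)$ for $s<\gamma+\theta$.

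The remainder $\rho'$ satisfies $\int\|\rho'\|_{L^\gamma(O)}^\gamma dt\lesssim\varepsilon_h$ by (22), and $\int\|\rho'\|_{3\gamma}^\gamma dt\lesssim h^{-\sigma}$ by (16). Interpolation gives

$$\int_0^T\|\rho'\|_{L^s(O)}^\gamma dt\lesssim\varepsilon_h^{1-\beta}h^{-\sigma\beta},\qquad\frac1s=\frac{1-\beta}\gamma+\frac\beta{3\gamma} .$$

At $s=3/2$ we have $\beta=3/2-\gamma$. The power of $h$ is then positive exactly when $a(2\gamma-1)>\sigma(3-2\gamma)$. If $a=\sigma/2$, this holds because $\gamma>7/6$. If $a=1-1/\gamma$, it is (7). By continuity, some $s>3/2$ works.

Finally, $\|m_h\|_{L^{2s/(s+1)}(O)}\lesssim\|\rho_h\|_{L^s(O)}^{1/2}$ and $2s/(s+1)>6/5$. This bounds $m_h$. Since $u_h$ is bounded in $L^2(0,T;L^6)$, it also bounds $\Theta_h=m_h\otimes u_h$. ∎

## 7. Weak limits

Pass to a subsequence such that $\rho_h\rightharpoonup\rho$, $u_h\rightharpoonup u$, and $\rho_h$ generates a Young measure. We write $\langle g\rangle$ or $\langle g(\xi)\rangle$ for averages with respect to this measure. An overline denotes a weak limit.

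By (9), $G_hu_h\rightharpoonup\nabla u$ in $L^2((0,T)\times\mathbb R^3)$. Since $u=0$ outside the Lipschitz domain $\Omega$, we have $u\in L^2(0,T;H_0^1)$. By separability we may assume that $\overline{b\operatorname{div}u}$, the weak $L^2$ limit of $b(\rho_h)\operatorname{div}u_h$, exists for every $b$ in the uniform closure of $\mathcal B$.

Let $g_h$ be $\rho_h$, a component of $m_h$, or $b(\rho_h)$ with $b\in\mathcal B$, and let $g$ be its weak limit. We claim that $g_hu_h\to gu$ in distributions.

By (5), (11) and Lemma 2, the function $t\mapsto\int\hat g\,\zeta$ is bounded in $BV(0,T)$ for each $\zeta\in C_c^\infty(\Omega)$. Also $g_h$ is bounded in $L^\infty(0,T;L^1)$, and $\hat g-g_h\to0$ in $L^1(Q)$. So $J(\zeta g_h)$ converges strongly in $L^2$ for each fixed even spatial mollifier $J$. Now write
$$\int\zeta g_hu_h\,dx=\int J(\zeta g_h)\,u_h\,dx+\int\zeta g_h(u_h-Ju_h)\,dx .$$
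By (8), $u_h-Ju_h$ is uniformly small in $L^2(0,T;L^r)$ for $r<6$ when the radius of $J$ is small. Moreover $\zeta g_h$ is bounded in $L^2(0,T;L^{r'})$ for some $r'>6/5$. This proves the claim.

Consequently $b(\rho_h)u_h\rightharpoonup\langle b\rangle u$ and $m_h\rightharpoonup\rho u$ weakly in $L^1(Q)$, and $\Theta_h\rightharpoonup\rho u\otimes u$ weakly in $L^1((0,T)\times O)$. By (5), (10) and Lemma 2, the limit satisfies (1) with the initial data, but with $\langle p\rangle$ in place of $p(\rho)$.

Let $S\Subset Q$ be a measurable set on which $u$ is bounded. Expanding the square gives $\int_S\rho_h|u_h-u|^2\to0$. Hence

$$\rho_h|u_h-u|^2\to0\quad\text{in measure on }Q. \tag{29}$$

## 8. The effective viscous flux

**Proposition 6.** *For every $b$ in the uniform closure of $\mathcal B$, and in particular for $b=T_k$,*

$$\langle pb\rangle-\langle p\rangle\langle b\rangle=(2\mu+\lambda)\big(\overline{b\operatorname{div}u}-\langle b\rangle\operatorname{div}u\big)\quad\text{a.e. in }Q. \tag{30}$$

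**Proof.** It suffices to treat $b\in\mathcal B$. Let $S\Subset Q$ be a measurable set on which $u$ is bounded. Put
$$g_h=b(\rho_h)-\langle b\rangle,\qquad F_h=1_Sg_h,\qquad u_S=1_Su .$$
We must show that

$$\int_Q\big(p_h-(2\mu+\lambda)\operatorname{div}u_h\big)F_h\to0. \tag{31}$$

Embed $Q$ in a large torus $\mathbb T^4$. Write $\approx$ when a difference tends to zero in $L^r(\mathbb T^4)$ for every $r<\infty$. Let $\operatorname{Div}$ be the space–time divergence, and let $\mathcal Q=\nabla_{t,x}\Delta_{t,x}^{-1}\operatorname{Div}$. The operator $\mathcal Q$ is bounded on $L^r$ for $1<r<\infty$, and is of weak type $(1,1)$.

*Step 1: $\mathcal Q(F_h,F_hu_S)\approx0$.* This is an interpolation argument in the style of Murat's lemma. Since $b(x)^2\lesssim x$, (29) and the $L^2$ bound on $u_h$ give $b(\rho_h)(u_h-u)\to0$ in $L^1(Q)$.

By (11) and Lemma 2(d), $\operatorname{Div}\big(b(\rho_h)(1,u)\big)$ is therefore the sum of a term $\operatorname{Div}e_h$, with $e_h\to0$ in $L^1$, and a term bounded in $L^1$. In the limit, $\operatorname{Div}\big(\langle b\rangle(1,u)\big)$ is a finite measure. So for $\psi\in C_c^\infty(Q)$,

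$$\operatorname{Div}\big(\psi g_h(1,u)\big)=\operatorname{Div}(\psi e_h)+\text{a bounded sequence of measures}.$$

The weak type bound gives $\mathcal Q(\psi e_h)\to0$ in measure. The operator $\nabla_{t,x}\Delta_{t,x}^{-1}$ is compact from measures to $L^1$. So $\mathcal Q(\psi g_h(1,u))$ is precompact in measure. It also tends weakly to zero in $L^2$, and hence strongly in $L^1$.

Now approximate $1_S$ by such functions $\psi$, boundedly and almost everywhere. The error is small in $L^2$ uniformly in $h$, because $g_h$ is bounded and $u$ is fixed. Thus $\mathcal Q(F_h,F_hu_S)\to0$ in $L^1$. This sequence is bounded in every $L^r$ with $r<\infty$, which proves Step 1.

*Step 2: the test field.* Let $J_\epsilon$ be a space–time mollifier of radius $\epsilon=h^{3/4}$, and put

$$(W_h,W_h')=J_\epsilon(\mathrm{Id}-\mathcal Q)(F_h,F_hu_S).$$

Then $\partial_tW_h+\operatorname{div}W_h'=0$ exactly. By Lemma 2(d), translations of size $\epsilon$ change $b(\rho_h)$ by $O(h^{1/4})$ in $L^1$ near $S$. The other factors in $F_h$ and $F_hu_S$ are fixed bounded functions. With Step 1 this gives

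$$W_h\approx F_h\approx1_SW_h,\qquad W_h'\approx W_hu_S. \tag{32}$$

Let $\Delta^{-1}$ be the spatial inverse Laplacian, acting on the part with zero spatial mean. Put $\mathcal R=\nabla^2\Delta^{-1}$ and $\varphi_h=\nabla\Delta^{-1}W_h$. The spatial mean of $W_h$ is constant in time and tends to zero. Hence

$$\nabla\varphi_h=\mathcal RW_h,\qquad\partial_t\varphi_h=-\mathcal RW_h',\qquad\operatorname{div}\varphi_h\approx F_h .$$

So $\varphi_h\rightharpoonup0$ in $W^{1,r}(\mathbb T^4)$ for all $1<r<\infty$, and $\varphi_h\to0$ uniformly. The mollification gives
$$\|\nabla_{t,x}\varphi_h\|_\infty\le C_r\,\epsilon^{-4/r},\qquad\|\nabla^2\varphi_h\|_{L^2}\lesssim\epsilon^{-1}. \tag{33}$$

For every fixed $\chi\in L^\infty(\mathbb T^4)$,

$$\mathcal R(\chi W_h)\approx\chi\,\mathcal RW_h. \tag{34}$$

Indeed, for smooth $\chi$ the product rule gives $\Delta(\chi\Delta^{-1}W_h)\approx\chi W_h$ and $\nabla^2(\chi\Delta^{-1}W_h)\approx\chi\mathcal RW_h$. The general case follows in $L^r$ by approximating $\chi$ in $L^{2r}$.

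*Step 3: testing the scheme.* Choose $\zeta\in C_c^\infty(Q)$ with $\zeta=1$ on $S$, and use $v=\zeta\varphi_h$ in (17). By (33) with $r$ large, the errors in (10) and (17) tend to zero after integration in time. So does the error from replacing $\hat m$ by $m_h$.

Since $u_h\in H(\operatorname{div})$ and $\varphi_h$ is a gradient,

$$-(u_h,\Delta v)=(\operatorname{div}u_h,\operatorname{div}v)+(u_h,\operatorname{curl}(\nabla\zeta\times\varphi_h)).$$

By (9), the last term tends to zero in $L^1(0,T)$. The other terms containing derivatives of $\zeta$ vanish because $\varphi_h\to0$ uniformly. By Corollary 5, the integral in (31) thus equals

$$\int_Q\zeta\,m_h\cdot\big(\mathcal RW_h'-(\mathcal RW_h)u_h\big)+o(1).$$

By (32) and (34), $\mathcal RW_h'\approx(\mathcal RW_h)u_S$ and $\mathcal RW_h\approx1_S\mathcal RW_h$. By Corollary 5 again, the last integral equals

$$\int_Sm_h\cdot(\mathcal RW_h)(u-u_h)+o(1).$$

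On $S$, the function $|m_h||u-u_h|$ is bounded in $L^{1+\delta}$ for some $\delta>0$, and tends to zero in measure by (29). So it tends to zero in $L^{1+\delta/2}(S)$. Since $\mathcal RW_h$ is bounded in every $L^r$ with $r<\infty$, (31) follows. ∎

## 9. Strong convergence of the density

We follow the oscillation defect argument of [FNP], and keep track of the numerical defect $R_b$.

*Step 1: the oscillation bound.* Since $p$ is convex and $T_k$ is concave,

$$\langle pT_k\rangle-\langle p\rangle\langle T_k\rangle\ge\big\langle(p(\xi)-p(\rho))(T_k(\xi)-T_k(\rho))\big\rangle\ge\big\langle|T_k(\xi)-T_k(\rho)|^{\gamma+1}\big\rangle. \tag{35}$$

The integral over $Q$ of the right side of (30), with $b=T_k$, is at most
$$C\Big(\int_Q\langle|T_k-\langle T_k\rangle|^2\rangle\Big)^{1/2}\le C\Big(\int_Q\langle|T_k(\xi)-T_k(\rho)|^2\rangle\Big)^{1/2},$$
with $C$ independent of $k$. Hölder's inequality, followed by Fatou's lemma as $k\to\infty$, gives

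$$\int_Q\langle|\xi-\rho|^{\gamma+1}\rangle<\infty. \tag{36}$$

*Step 2: the limit satisfies (2).* Choose a concave nondecreasing $b_1\in\mathcal B$ that equals $x$ on $[0,1]$ and is constant on $[3,\infty)$. Put $b_j(x)=jb_1(x/j)$ and $\beta_j=\langle b_j\rangle$. Since $|b_j''|\lesssim j^{1-\gamma}P''$, we have $\|R_{b_j}\|_{L^1(Q)}\lesssim j^{1-\gamma}$, uniformly in $h$ and $j$.

Letting $h\to0$ in (11) gives, on $[0,T)\times\mathbb R^3$ and with initial value $b_j(\rho_0)$,

$$\partial_t\beta_j+\operatorname{div}(\beta_ju)=s_j+\mathfrak m_j,\qquad s_j=\overline{(b_j-\xi b_j')\operatorname{div}u}.$$

Here $\mathfrak m_j$ is a measure of total variation $O(j^{1-\gamma})$.

Let $b\in\mathcal B$ with $\operatorname{supp}b'\subset[0,A]$. Mollify this equation in space, apply the chain rule for functions of bounded variation in time, and use the commutator lemma of DiPerna and Lions [DL]. The lemma applies because $\beta_j\in L^\infty$ and $u\in L^2(0,T;H^1(\mathbb R^3))$. We obtain

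$$\partial_tb(\beta_j)+\operatorname{div}(b(\beta_j)u)+(\beta_jb'(\beta_j)-b(\beta_j))\operatorname{div}u=b'(\beta_j)s_j+\mathfrak m_j', \tag{37}$$

with initial value $b(b_j(\rho_0))$ and $\|\mathfrak m_j'\|\le\|b'\|_\infty\|\mathfrak m_j\|$.

Let $j\ge2A$. We have $0\le b_j-\xi b_j'\le b_j1_{\{\xi\ge j\}}$. If $\beta_j\le A$ and $\xi\ge j$, then $j\le b_j(\xi)\le2|b_j(\xi)-\beta_j|$. Since $b_j$ is 1-Lipschitz, the Cauchy–Schwarz inequality and (36) give

$$\|b'(\beta_j)s_j\|_{L^1(Q)}^2\lesssim\int_{\{\beta_j\le A\}}\langle b_j^21_{\{\xi\ge j\}}\rangle\lesssim j^{1-\gamma}\int_Q\langle|b_j-\beta_j|^{\gamma+1}\rangle\lesssim j^{1-\gamma}.$$

As $j\to\infty$ we have $\beta_j\to\rho$ in $L^1$, so (37) becomes (2) for $b\in\mathcal B$. Constants satisfy (2) trivially. Approximating $b$ and $xb'$ uniformly extends (2) to all $b$ in the definition, and also to $b(x)=L_k(x)-(1+\log k)x$.

*Step 3: conclusion.* By Step 2 and conservation of mass, for a.e. $t$,

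$$\int_\Omega L_k(\rho(t))=\int_\Omega L_k(\rho_0)-\int_0^t\!\!\int_\Omega T_k(\rho)\operatorname{div}u .$$

Since $R_{L_k}\ge0$, the limit of (11) gives

$$\int_\Omega\langle L_k\rangle(t)\le\int_\Omega L_k(\rho_0)-\int_0^t\!\!\int_\Omega\overline{T_k\operatorname{div}u}.$$

By (30) and (35), $\overline{T_k\operatorname{div}u}\ge\langle T_k\rangle\operatorname{div}u$. Subtracting,

$$0\le\int_\Omega\big(\langle L_k\rangle-L_k(\rho)\big)(t)\le\int_Q|T_k(\rho)-\langle T_k\rangle|\,|\operatorname{div}u| .$$

The factor $|T_k(\rho)-\langle T_k\rangle|$ tends to zero a.e. as $k\to\infty$. It is dominated by $\langle|\xi-\rho|\rangle$, which lies in $L^2(Q)$ by (36). So the right side tends to zero.

The middle term is nondecreasing in $k$, because $L_{k'}-L_k$ is convex for $k'>k$. Hence it vanishes for every $k$. Since $L_k$ is strictly convex on $[0,k]$, the Young measure is a Dirac mass almost everywhere. Thus $\rho_h\to\rho$ in measure and $\langle p\rangle=p(\rho)$.

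By (29), also $\sqrt{\rho_h}\,u_h\to\sqrt\rho\,u$ in measure. The strong convergences in Theorem 1 now follow from the energy bound, Corollary 5 and Vitali's theorem. Finally, sum (13) over the time steps and use $A_h^0(u_h,u_h)\ge\|G_hu_h\|_2^2$. Fatou's lemma and weak lower semicontinuity give the energy inequality. This completes the proof of Theorem 1. ∎
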